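\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{problem}[equation]{Problem}
\newtheorem{eg}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
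\DeclareMathOperator{\id}{id}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2}\ }

\begin{document}

\title{Real-analytic symplectic actions of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ have finite index in $\SL(n,\Z)$, with $n\ge3$ (or, more
generally, let $\Gamma$ be a non-uniform lattice in a simple linear Lie
group of real rank at least two). Is there a closed symplectic manifold
on which $\Gamma$ has a Hamiltonian action with infinite image? We show
that there is no real-analytic action of this kind. In fact, in any
real-analytic symplectic action with infinite image, some element
of~$\Gamma$ acts on cohomology with spectral radius greater than one.
Nothing is assumed about the dimension or topology of the manifold, and
the action need not be ergodic.
\end{abstract}

\keywords{Hamiltonian action, Zimmer program, lattice, nilmanifold,
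invariant measure}

\maketitle

\section{Introduction}

The symplectic branch of the Zimmer program began with a theorem of
Polterovich \cite[\S1.6]{Polterovich}, proved by means of Floer
homology. We state it for the groups considered in this paper.

\begin{notation}
Throughout, $G$ is the group of real points of a connected, simply
connected, semisimple real algebraic group, every simple factor of which
has real rank at least~$2$, and $\Gamma$ is a lattice in~$G$. (Lattices
in other connected linear groups with the same Lie algebra are treated
by lifting them to~$G$.)
\end{notation}

\begin{thm}[Polterovich]
If
\begin{itemize}
\item $\Gamma$ is irreducible and non-uniform, and
\item $(M,\omega)$ is a closed symplectic manifold with $\pi_2(M)=0$,
\end{itemize}
then every Hamiltonian action of\/~$\Gamma$ on~$M$ has finite image.
\end{thm}

Later finiteness theorems also restrict the manifold. Franks and Handel
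\cite{FranksHandel} treat surfaces. The work of Brown, Fisher and Hurtado
\cite{BFH} and of Lee and Miller \cite{LeeMiller} on Zimmer's conjecture
applies when $\dim M$ is small in comparison with~$G$. Atallah and
Shelukhin \cite{AtallahShelukhin} exclude Hamiltonian torsion, and
therefore actions of the full group $\SL(n,\Z)$, on Calabi--Yau and
negative monotone manifolds. On the other hand, $G$ itself is known not
to embed in the Hamiltonian group of any closed symplectic manifold (see
\cite{KLM}). For lattices, the corresponding problem has remained open.

\begin{problem}\label{Problem}
Which lattices $\Gamma$ have a Hamiltonian action with infinite image on
some closed symplectic manifold? In particular, does any finite-index
subgroup of $\SL(n,\Z)$, $n\ge3$, have one?
\end{problem}

\begin{eg}\label{UnitaryEg}
A homomorphism $\Gamma\to\mathrm U(k)$ with infinite image gives a
real-analytic Hamiltonian action with infinite image on
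$\mathbb P(\C^k\oplus\C)$. Some uniform lattices have such homomorphisms.
\end{eg}

\begin{defn}
We say that $\Gamma$ satisfies \emph{condition}~(F) if every
homomorphism from~$\Gamma$ to a compact Lie group has finite image.
\end{defn}

By Margulis's superrigidity and arithmeticity theorems
\cite[Chaps.~VII and~IX]{Margulis}, every irreducible non-uniform lattice
satisfies~(F). Induction of representations shows that (F) passes to
subgroups of finite index.

\begin{thm}\label{Main}
Suppose
\begin{itemize}
\item $\Gamma$ satisfies condition \textup{(F)},
\item $M$ is a closed, connected, real-analytic manifold, with a
$C^\infty$ symplectic form~$\omega$, and
\item $\Gamma$ acts on~$M$, with infinite image, by real-analytic
diffeomorphisms that preserve~$\omega$.
\end{itemize}
Then there exist $\gamma\in\Gamma$ and an even integer~$u$, such that
$\gamma$ has spectral radius greater than~$1$ on $H^u(M;\R)$.
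\end{thm}

Hamiltonian diffeomorphisms act trivially on cohomology. So
Theorem~\ref{Main} and Example~\ref{UnitaryEg} solve
Problem~\ref{Problem} for real-analytic actions.

\begin{cor}
The lattice $\Gamma$ has a real-analytic Hamiltonian action with infinite
image on some closed symplectic manifold if and only if it fails to
satisfy~\textup{(F)}. In particular, if\/ $\Gamma$ has finite index in
$\SL(n,\Z)$, with $n\ge3$, then every real-analytic Hamiltonian action
of\/~$\Gamma$ on a closed symplectic manifold has finite image.
\end{cor}

We do not settle the $C^\infty$ case. Analyticity is needed because the
proof starts from the linearization theorem of Rodriguez Hertz and Wang
\cite{RHWgerm}, which is quoted as Theorem~\ref{Germ}.

The closest earlier work is their paper \cite{RHWvolume}. It shows that
an analytic action with an ergodic invariant volume is homogeneous on an
open set of full measure, by constructing a parallelism on a bundle of
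charts and integrating it. It also announces a longer version that
covers arbitrary invariant measures and gives local product structures
for non-ergodic volumes. Propositions~\ref{Charts} and~\ref{Tubes}, and
the first two steps of Proposition~\ref{Nilmanifold}, are statements of
that type, and we claim no priority for them. We prove them in full from
Theorem~\ref{Germ}.

A model on an open dense set does not determine the topology of~$M$, as
the examples of Katok and Lewis \cite{KatokLewis} show. The main work is
to obtain a cohomology class of~$M$ with no information about the
complement of that set. In Section~\ref{MeasSect}, we construct local
models around every \emph{limit} of ergodic components of the volume. In
Section~\ref{SympSect}, Stokes' theorem on the resulting compact family
forces all of the models to be nilmanifolds. In Section~\ref{TopSect},
the models are glued into a compact orbifold. This orbifold carries an
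expanded cohomology class, of the kind introduced by Ruelle and Sullivan
\cite{RuelleSullivan}. We show that the class has a representative that
is compactly supported in the part of the orbifold that embeds in~$M$.

\section{The measurable setting}\label{MeasSect}

In this section, $\Gamma$ acts analytically on a closed analytic
manifold~$M$. Neither condition~(F) nor a symplectic form is needed.

\begin{notation}
A \emph{$G$-module} is a finite-dimensional representation of~$G$. For a
$G$-module~$E$, we write $E=E^G\oplus E'$, where $E'$ is the sum of the
nontrivial irreducible submodules.
\end{notation}

We use the following standard forms of the Borel Density Theorem
\cite[\S3.2]{ZimmerBook}. The use of the second one to make a geometric
tensor constant is familiar; for example, it is applied to curvature in
\cite[Thm.~3.1]{WitteZimmer}.

\begin{lem}\label{Borel}
Let $E$ be a $G$-module.
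\begin{enumerate}
\item Every $\Gamma$-invariant subspace of~$E$ is $G$-invariant.
\item Every finite $\Gamma$-invariant measure on~$E$ is carried
by~$E^G$. Hence, an equivariant measurable map to~$E$, from a
$\Gamma$-space with finite invariant measure, takes almost all of its
values in~$E^G$, and is $\Gamma$-invariant.
\end{enumerate}
\end{lem}

For a real $G$-module $V$ of dimension $\dim M$, let $F$ be the bundle of
linear isomorphisms $b\colon V\to T_xM$. We let $\Gamma$ act on~$F$ by
$\gamma b=D\gamma\circ b\circ\gamma^{-1}$. The next theorem is
\cite[Part~I, Thm.~1.1]{RHWgerm}, after the usual reduction of its
compact cocycle to one with ergodic skew product (cf.\
\cite[Part~I]{RHWvolume}).

\begin{thm}[Rodriguez Hertz--Wang]\label{Germ}
For any ergodic $\Gamma$-invariant probability measure~$\nu$ on~$M$,
there exist
\begin{itemize}
\item a $G$-module $V$ of dimension $\dim M$,
\item a compact subgroup $K$ of\/ $\GL(V)$ that centralizes~$G$,
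\item a $(\Gamma\times K)$-invariant, $\Gamma$-ergodic probability
measure $\eta$ on~$F$ that projects to~$\nu$,
\item an invariant conull set that meets each fiber of~$F$ in at most one
$K$-orbit, and
\item on this set, a measurable family of analytic germs
$\psi_b\colon(V,0)\to M$, with $D_0\psi_b=b$,
\end{itemize}
such that, for $\gamma\in\Gamma$ and $k\in K$,
\begin{equation}\label{Equivariance}
\gamma\circ\psi_b=\psi_{\gamma b}\circ\gamma
\qquad\text{and}\qquad \psi_{bk}=\psi_b\circ k .
\end{equation}
\end{thm}

We first show that these germs form a manifold. The proof uses Ratner's
polynomial drift \cite{Ratner}, in the simple form that is available for
measures invariant under a semisimple group \cite{Einsiedler}.

\begin{prop}\label{Charts}
In the setting of Theorem~\ref{Germ}, there exist
\begin{itemize}
\item an analytic manifold $P$, not necessarily connected, with an
analytic action of\/ $\Gamma\times K$, in which $K$ acts freely,
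\item a finite-dimensional Lie algebra $\fr l\supset\fr k$ of analytic
vector fields that trivializes~$TP$,
\item a probability measure on~$P$, again called~$\eta$, and
\item germs $\psi_p\colon(V,0)\to M$, with $\psi_p(v)$ analytic near
$P\times\{0\}$,
\end{itemize}
such that
\begin{enumerate}
\item $\Gamma\times K$ normalizes~$\fr l$, and the action of\/~$\Gamma$
on~$\fr l$ extends to~$G$,
\item $\eta$ has constant density with respect to~$\fr l$, and is
preserved by the local flows of\/~$\fr l$,
\item \eqref{Equivariance} holds at every point of~$P$, and
$p\mapsto D_0\psi_p$ is a measure-space isomorphism $(P,\eta)\to(F,\eta)$,
and
\item the derivative of $p\mapsto\psi_p(0)$ is $D_0\psi_p\circ e$, for a
$(G\times K)$-equivariant linear map $e\colon\fr l\to V$ with
kernel\/~$\fr k$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $E=V\oplus\fr{gl}(V)$. We use the following terminology.
\begin{itemize}
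\item A \emph{chart} is an invertible analytic germ
$\phi\colon(E,0)\to F$, and $\phi(0)$ is its \emph{center}. The set~$\cC$
of charts has the topology of convergence of Taylor coefficients. The
group $\Gamma\times K$ acts on~$E$ and on~$F$, so it acts on~$\cC$ by
conjugation.
\item The formula $\phi_b(v,A)=D_v\psi_b\circ(I+A)$ defines an
equivariant map $b\mapsto\phi_b$, by which we regard $\eta$ as a measure
on~$\cC$. On a conull set, a chart is determined by its center.
\item A set of charts is \emph{bounded} if the centers lie in a compact
set and, in local coordinates, the charts and their inverses extend to
uniformly bounded holomorphic maps on complex balls of a fixed radius.
The space $\cC$ is a countable union of compact bounded sets.
\item We write $\phi u$ for $\phi\circ u$, where $u\colon(E,0)\to E$ is
an invertible germ with $u(0)$ small. We say that $u$ \emph{preserves
$\eta$ on~$C$} if $\eta(Au)=\eta(A)$ for all Borel sets $A\subset C$.
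\item Let $\fr l$ be the set of germs~$\xi$ of analytic vector fields at
$0\in E$ such that, for each bounded set~$C$, the flow $e^{t\xi}$
preserves $\eta$ on~$C$ for all small~$t$.
\end{itemize}

\step{1}{Suppose $(u_n-\id)/\epsilon_n\to\xi$ uniformly on a complex
ball, with $\epsilon_n\to0^+$. If, for each bounded~$C$, the germ $u_n$
preserves $\eta$ on~$C$ for all large~$n$, then $\xi\in\fr l$.}
Fix~$C$ and a small $t>0$. On a smaller ball, the iterates
$u_n^{\pm\lfloor t/\epsilon_n\rfloor}$ converge to $e^{\pm t\xi}$, and
all of the intermediate iterates carry $C$ into one bounded set. In the
weak limit, $e^{t\xi}$ and $e^{-t\xi}$ each push $\eta|_C$ forward to a
measure that is $\le\eta$. Since $C$ is arbitrary, the two inequalities
give $\xi\in\fr l$.

Applying this to products and commutators of flows shows that $\fr l$ is
a Lie algebra. It is clearly $(\Gamma\times K)$-invariant. If
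$\xi\in\fr l$ and $\xi(0)=0$, then $\phi e^{t\xi}$ and~$\phi$ have the
same center, so $\xi=0$. Hence $\fr l$ is finite-dimensional. It is
$G$-invariant, by Lemma~\ref{Borel} applied to jets of each order. Fix a
$G$-invariant complement $\fr w$ to $\{\xi(0):\xi\in\fr l\}$ in~$E$.

\step{2}{Construction of symmetries.}
Let $\widehat\cC=(G\times\cC)/\Gamma$ be the suspension, with its ergodic
$G$-invariant probability measure~$\widehat\eta$. We view $z=[g,\phi]$ as
the chart $w\mapsto[g,\phi(g^{-1}w)]$ of a fiber of $(G\times F)/\Gamma$.
Then $G$ acts on these charts by conjugation, and
$zu=[g,\phi\,(g^{-1}ug)]$. Fix a unipotent one-parameter subgroup
$\{n_t\}$ of~$G$ that projects nontrivially to every simple factor. It is
ergodic for~$\widehat\eta$, by Moore's theorem \cite[\S2.2]{ZimmerBook}.

Choose a compact bounded set $C_0\subset\widehat\cC$, of measure
$>0.99$, on which the center map is injective. There are a complex ball
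$B$ about~$0$ and a much smaller number $\delta_0>0$ with the following
property. If $z,z'\in C_0$ and $z'(0)=z(w)$, with $|w|\le\delta_0$, then
$z^{-1}z'$ is holomorphic and uniformly bounded on~$2B$, and it tends to
the identity as $w\to0$, uniformly in~$z$.

Call a germ $u$, with $|u(0)|\le\delta_0$, a \emph{symmetry} if it
commutes with $\{n_t\}$ and pushes $\widehat\eta|_A$ forward to a measure
$\le\widehat\eta$, for some $A\subset C_0$ of positive measure. In that
case, $n_t$ fixes the segment $[0,u(0)]$ pointwise. Analytic continuation
along this segment extends $z\mapsto zu$ to an injective map~$T_u$ that
commutes with $\{n_t\}$ and is defined almost everywhere. The measures
$(T_u)_*\widehat\eta$ and $\widehat\eta$ are ergodic and not mutually
singular, so they are equal. This has three consequences.
\begin{itemize}
\item The germ $u$ preserves $\widehat\eta$ on any set of charts that
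extend to local diffeomorphisms of a ball about~$0$ containing~$u(0)$.
\item We have $u=z^{-1}z'$ for some $z,z'\in C_0$.
\item If $u'$ is also a symmetry and $|uu'(0)|\le\delta_0$, then $uu'$ is
a symmetry. (Take $A=C_0\cap T_u^{-1}C_0$.)
\end{itemize}

Call $z\in C_0$ \emph{generic} if, for every bounded continuous~$f$, the
averages of $f$ and of $f1_{C_0}$ along $\{n_tz:0\le t\le T\}$ converge
to their integrals. Suppose $z$ and $z'=zu$ are generic,
$|u(0)|\le\delta_0$, and $u$ commutes with $\{n_t\}$. Then
$n_tz'=(n_tz)u$ whenever $n_tz\in C_0$, and composition with~$u$ is
continuous on~$C_0$. Comparing the two orbits shows that $u$ is a
symmetry, with $A=C_0$.

\step{3}{For some $\delta\in(0,\delta_0)$, no symmetry has
$u(0)\in\fr w$ and $0<|u(0)|\le\delta$.}
Suppose that $u_n$ are symmetries, with $0\ne u_n(0)\in\fr w$ and
$u_n(0)\to0$. Choose $\rho<\delta_0/3$, such that $\|Du-I\|\le1/2$ on~$B$
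for every symmetry with $|u(0)|\le3\rho$. Let $k_n$ be the first $k$ with
$|u_n^k(0)|>\rho$. For large~$n$ and all $k\le k_n$, the germ $u_n^k$ is
a symmetry with $|u_n^k(0)|\le3\rho$. Summing the differences
$u_n^j(u_n(x))-u_n^j(x)$ gives
\[
\bigl|u_n^k(x)-x-k\bigl(u_n(x)-x\bigr)\bigr|\le\tfrac k2\,|u_n(x)-x|
\qquad(x\in\tfrac12B,\ k\le k_n).
\]
Therefore $k_n$ is finite, $k_n|u_n(0)|\ge2\rho/3$, and $k_n(u_n-\id)$ is
uniformly bounded on~$\frac12B$. By Montel's theorem, a subsequence of
$(u_n-\id)/|u_n(0)|$ converges to a field~$\xi$, and $\xi(0)$ is a unit
vector in~$\fr w$. By Fubini's theorem, for almost every $g\in G$, the
germs $g^{-1}u_ng$ satisfy the hypothesis of Step~1. So
$g^{-1}\xi\in\fr l$, and thus $\xi\in\fr l$. This contradicts the choice
of~$\fr w$.

\step{4}{There are $\delta'>0$ and a set $C'\subset C_0$ of positive
measure, such that no $z,z'\in C'$ satisfy $z'(0)=z(w)$ with $w\in\fr w$
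and $0<|w|<\delta'$.}
Choose a compact set~$C$ of generic points, with measure $>0.99$. Let
$C'$ consist of the points of~$C$ whose orbit spends at least $90\%$ of
every interval $[0,T]$ in~$C$. By the maximal ergodic theorem, $C'$ has
positive measure. Suppose $z_n$ and $z'_n=z_nu_n$ belong to~$C'$, with
$0\ne w_n=u_n(0)\in\fr w$ and $w_n\to0$. Put $u_n(t)=n_tu_nn_{-t}$. Each
Taylor coefficient of $u_n(t)$ is a polynomial in~$t$, whose degree is
bounded independently of~$n$.

Call $t$ \emph{good} if $n_tz_n$ and $n_tz_n'$ are both in~$C$. If $t$ is
good and $|n_tw_n|\le\delta$, then
\begin{equation}\label{Drift}
u_n(t)=(n_tz_n)^{-1}(n_tz_n').
\end{equation}
Indeed, the identity $n_tz_n=n_t\circ z_n\circ n_{-t}$ holds on the
intersection of two convex sets that contain $0$ and~$n_tw_n$.

If $\{n_t\}$ fixes~$w_n$, then \eqref{Drift} bounds each coefficient of
$u_n(t)$ on an unbounded set of times. So $u_n$ commutes with $\{n_t\}$,
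and is a symmetry. For large~$n$, this contradicts Step~3.

Hence there is a first time $T_n>0$ with $|n_{T_n}w_n|=\delta$, and
$T_n\to\infty$. For some $c>0$ that depends only on~$E$, we have
$|n_tw_n|\ge c\delta$ on at least half of $[0,T_n]$. At least $80\%$ of
this interval is good, so we may choose a good time $t_n$ in that half.
By \eqref{Drift} and the inequalities of Remez and Markov, each
coefficient of $u_n(t)$ has derivative $O(1/T_n)$ on $[0,T_n]$. Therefore
a subsequence of $u_n(t_n)$ converges to a germ $u=z^{-1}z'$, with
$z,z'\in C$, that commutes with $\{n_t\}$. This is a symmetry with
$u(0)\in\fr w$ and $c\delta\le|u(0)|\le\delta$, which again contradicts
Step~3.

\step{5}{Construction of $P$.}
Since $\fr w$ is $G$-invariant, a slice of~$C'$ gives a compact bounded
set $C_1\subset\cC$, with $\eta(C_1)>0$, that has the separation property
of Step~4. Let $L_0$ be a small ball in the local Lie group of germs
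generated by~$\fr l$. As $l\to\id$, the set $C_1l$ has the same measure
as~$C_1$ and lies in any given neighborhood of~$C_1$. Hence, if $L_0$ is
small enough, the set
\[
C_2=\{\phi\in C_1:\ \phi l\in C_1\text{ for more than $90\%$ of }
l\in L_0\}
\]
has positive measure. Let $\phi$ and $\phi'=\phi u$ be very close points
of~$C_2$. By the Implicit Function Theorem, the condition
$(l^{-1}ul')(0)\in\fr w$ defines a map $l\mapsto l'$ that is $C^1$-close
to the identity. So we can choose $l$ with $\phi l$ and $\phi'l'$ both
in~$C_1$. The separation property gives $\phi l=\phi'l'$. Thus, some
connected local orbit of~$\fr l$ has positive measure.

Let $P$ be the $(\Gamma\times K)$-saturation of this local orbit, with
the analytic structure given by local orbits. The elements of~$\fr l$
become vector fields that trivialize~$TP$. By ergodicity, $\eta(P)=1$.
The measure is invariant under the local flows, so it has a positive
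smooth density. This density is $\Gamma$-invariant, because $G$ acts
on~$\fr l$ with determinant~$1$, so it is constant.

Almost every $p\in P$, and therefore every $p\in P$, has the form
$(v,A)\mapsto D_v\psi_p\circ(I+A)$. This defines~$\psi_p$. On such
charts, $k\in K$ acts by composition with $(v,A)\mapsto(kv,k(I+A)-I)$, so
$\fr k\subset\fr l$. Finally, let $e(\xi)$ be the $V$-component
of~$\xi(0)$. If $e(\xi)=0$, then the flow of~$\xi$ moves centers within
the fibers of~$F$. A conull set meets each fiber in at most one
$K$-orbit, so $\xi\in\fr k$.
\end{proof}

\begin{notation}
Suppose now that $\Gamma$ preserves a smooth volume~$m$. Let $\cE$ be the
support of the ergodic decomposition of~$m$, in the weak$^*$ compact
space of invariant probability measures. Because $\Gamma$ has
property~$(T)$, every element of~$\cE$ is ergodic \cite{GlasnerWeiss}.
\end{notation}

It is essential that the next result holds for every $\nu\in\cE$, rather
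than for almost every~$\nu$. Its proof uses property~$(T)$ to turn an
almost invariant measure into an invariant one, as in
\cite[Lem.~2.6]{KLZ} and \cite{LeeMiller}.

\begin{prop}\label{Tubes}
Let $\nu\in\cE$, and let $W$ be a $(G\times K)$-invariant complement to
$e(\fr l)$ in~$V$. Then $G$ acts trivially on~$W$. After replacing $P$
with an invariant, open, conull subset, there exist
\begin{itemize}
\item a $K$-invariant open ball $D$ about~$0$ in~$W$, and
\item a $\Gamma$-equivariant principal $K$-bundle
$\Theta\colon P\times D\to U_\nu$ over an open subset of~$M$, with
$\Theta(p,w)=\psi_p(w)$ near $P\times\{0\}$,
\end{itemize}
such that
\begin{enumerate}
\item $m|_{U_\nu}$ lifts to $\eta\otimes f(w)\,dw$, with $f$ smooth and
positive, and
\item $w\mapsto\nu_w=\Theta(\cdot,w)_*\eta$ induces a homeomorphism of
$D/K$ onto an open neighborhood of~$\nu$ in~$\cE$.
\end{enumerate}
\end{prop}

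\begin{proof}
Near the zero section, $\Theta(p,w)=\psi_p(w)$ induces a local
diffeomorphism from $(P\times W)/K$ to~$M$. Given a small $\epsilon>0$,
choose a compact $K$-invariant set $A\subset P$, with
$\eta(A)>1-\epsilon$, such that $\Theta(\cdot,0)$ is injective on~$A/K$.
Then $\Theta$ embeds $\Omega=(O\times D)/K$, for some $K$-invariant
neighborhood $O$ of~$A$ and some ball~$D$.

Let $\Sigma$ be a finite generating set of~$\Gamma$. The part of the zero
section over $A\cap\bigcap_{s\in\Sigma}s^{-1}A$ has an open neighborhood
$\Omega_1\subset\Omega$, such that $s\Omega_1\subset\Omega$ and
$\Theta\circ s=s\circ\Theta$ on~$\Omega_1$, for all $s\in\Sigma$. By the
definition of~$\cE$, the measure $\nu$ is a limit of absolutely
continuous invariant probability measures. One of these, say~$\nu'$,
satisfies $\nu'(\Theta\Omega_1)>1-(|\Sigma|+2)\epsilon$. Its lift
$\lambda$ to~$\Omega$ is an absolutely continuous measure on
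$(P\times W)/K$, with
\[
\|s_*\lambda-\lambda\|\le2(|\Sigma|+2)\epsilon\qquad(s\in\Sigma).
\]
If $\epsilon$ is small, property~$(T)$, applied to half-densities, gives
an absolutely continuous invariant probability measure on
$(P\times W)/K$. Lift it to $P\times W$ and project to~$W$.
Lemma~\ref{Borel} then shows that $W=W^G$.

Replace $P$ with $\Gamma O$, and set $\Theta(\gamma p,w)=\gamma\Theta(p,w)$
for $p\in O$ and $w\in D$. This is well defined, because it is the
analytic continuation of $\psi_{\gamma p}|_W$ to~$D$. It induces a local
diffeomorphism on $(P\times D)/K$. Suppose this is not injective. Then
the coincidences form a nonempty open set. So we can find distinct
$K$-orbits of points $(p,w)$ and $(p',w')$ with the same image, such that
the ergodic theorem for a random walk on~$\Gamma$ holds for~$1_O$ at both
$p$ and~$p'$. Since $\eta(O)>1/2$, some $\gamma$ carries both $p$
and~$p'$ into~$O$. This contradicts injectivity on~$\Omega$.

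Conclusion~(1) follows from the ergodicity of~$\eta$, and it implies that
every $\nu_w$ is in~$\cE$. The map $D/K\to\cE$ is continuous and
injective. If $D'$ is a smaller concentric ball, then the measures that
give positive mass to $\Theta(P\times D')$ form an open subset of~$\cE$.
Almost every measure in this subset is~$\nu_w$, for some $w\in D'$. So
every measure in it is~$\nu_w$, for some $w\in\overline{D'}$. This
proves~(2).
\end{proof}

\section{The symplectic setting}\label{SympSect}

From now on, $\Gamma$ preserves a symplectic form~$\omega$,
$\dim M=2n$, and $m=\omega^n$.

\begin{notation}\label{Atlas}
By Proposition~\ref{Tubes}, $\cE$ is locally connected. Fix a connected
component~$\cE_0$, and cover it by finitely many sets $D_j/K_j$. We
attach the index~$j$ to the corresponding objects $V_j$, $P_j$,
$\fr l_j$, $W_j$, $\Theta_j$ and~$U_j$.
\begin{itemize}
\item Define $\pi\colon\bigcup_jU_j\to\cE_0$ by
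$\pi(\Theta_j(p,w))=\nu_w$. The definitions agree on overlaps, because
they are continuous and assign to almost every point its ergodic
component.
\item Choose a partition of unity $\{\chi_j\}$ on~$\cE_0$, with $\chi_j$
smooth and compactly supported in~$D_j$. Smoothness does not depend on
the chart, because $U_i\cap U_j$ is conull for every measure in the
overlap.
\item Let $U$ be the set of $x\in\bigcup_jU_j$ such that $x\in U_j$
whenever $\pi(x)\in\operatorname{supp}\chi_j$. This set is open,
invariant, and conull for every $\nu\in\cE_0$. We regard each $\chi_j$ as
a function on~$U$.
\item Choose a $(G\times K_j)$-invariant complement $\fr m_j$ to
$\fr k_j$ in~$\fr l_j$, and identify $V_j$ with $\fr m_j\oplus W_j$. Then
$V_j'=\fr l_j'$. The derivative of~$\Theta_j$ gives
$(\Gamma\times K_j)$-equivariant frames
$\beta_j(p,w)\colon V_j\to T_{\Theta_j(p,w)}M$.
\item Let $\fr n_j$ be the subalgebra generated by~$\fr l_j'$. It is an
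ideal, because $\fr l_j^G$ normalizes~$\fr l'_j$.
\item Let $Q_{ij}$ be the fiber product of $\Theta_i$ and~$\Theta_j$ over
$U_i\cap U_j$. The \emph{transition} is the function
$z=\beta_j^{-1}\beta_i\colon Q_{ij}\to\Hom(V_i,V_j)$.
\end{itemize}
\end{notation}

\begin{lem}\label{Transition}
The transition $z$ is $\Gamma$-invariant, and its values are isomorphisms
of $G$-modules. The restriction of each value to~$V_i'$ extends to a Lie
algebra isomorphism $z\colon\fr n_i\to\fr n_j$. For $\xi\in\fr n_i$, the
pair $(\xi,z\xi)$ is a vector field on~$Q_{ij}$ that annihilates~$z$.
\end{lem}

\begin{proof}
The manifold $Q_{ij}$ has a finite invariant measure of full support, so
the first assertion follows from Lemma~\ref{Borel}. For $v\in V_i'$, the
pair $\hat v=(v,zv)$ is tangent to~$Q_{ij}$. The derivatives of~$z$ along
these fields define an equivariant map from $Q_{ij}$ to
$\Hom(V_i',\Hom_G(V_i,V_j))$. This module has no nonzero fixed vectors,
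so the derivatives vanish.

Hence, for any Lie polynomial~$q$, the field
\[
q(\hat v_1,\dots,\hat v_r)=\bigl(q(v_1,\dots,v_r),\,q(zv_1,\dots,zv_r)\bigr)
\]
is tangent to~$Q_{ij}$ and annihilates~$z$. If its first entry is zero,
then it is tangent to the $K_j$-orbits. Since $z$ is an embedding on each
of these orbits, the second entry is also zero. The converse holds by
symmetry.
\end{proof}

Thus, the algebras $\fr n_j$ fit together into a bundle $\mathbf n$ of
Lie algebras over~$U$, and the derivatives of the maps~$\Theta_j$ define
a bundle map $\mathbf n\to TU$.

\begin{defn}
A smooth tensor field on~$U$, or a smooth section of~$\mathbf n$ or of
one of its natural subquotients, is \emph{admissible} if its coefficients
in the frames~$\beta_j$ (or in~$\fr n_j$) are $\Gamma$-invariant
functions. By ergodicity, this means that they depend only on $w\in D_j$.
\end{defn}

The condition is consistent on overlaps, by Lemma~\ref{Transition}, so
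admissible objects can be patched with the functions~$\chi_j$. The form
$\omega$ is admissible, by Lemma~\ref{Borel}. Contraction and exterior
differentiation preserve admissibility. The map $\mathbf n\to TU$ takes
the pointwise bracket of admissible sections to the bracket of vector
fields, and these vector fields annihilate all admissible functions.

\begin{lem}\label{Stokes}
If $\alpha$ is an admissible $(2n-1)$-form on~$U$, then $\int_Ud\alpha=0$.
\end{lem}

\begin{proof}
Write $\chi_j\alpha=\iota_Z\omega^n$. The field $Z$ lifts to a
$K_j$-invariant field $\xi(w)+Y(w)$ on $P_j\times D_j$, where
$\xi(w)\in\fr l_j$, and $Y$ has compact support in~$D_j$. The flows
of~$\fr l_j$ preserve~$\eta$, so the divergence of this lift with respect
to $\eta\otimes f\,dw$ is $f^{-1}\operatorname{div}(fY)$. Its integral is
zero. Now sum over~$j$.
\end{proof}

The next result is a version, for families, of Chu's theorem that a
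unimodular symplectic Lie algebra is solvable \cite{Chu}.

\begin{prop}\label{Nilpotent}
Each $\fr n_j$ is nilpotent.
\end{prop}

\begin{proof}
Since $\cE_0$ is connected, all $\fr n_j$ are $G$-equivariantly
isomorphic to one algebra~$\fr n$. The algebra $\fr g\ltimes\fr n$ is
perfect, so the radical $\fr r$ of~$\fr n$ is nilpotent. Suppose that
$\fr s=\fr n/\fr r$ is nonzero.

\step{1}{There is a homomorphism $Y\mapsto\xi_Y$ from $\fr g$ to the
admissible sections of\/~$\mathbf n$, whose image in $T_xU$ is nonzero
for every $x\in U$.}
The action of~$\fr g$ on~$\fr s$ is by inner derivations, so it defines a
homomorphism $\fr g\to\fr s$. This is nonzero, because $\fr s$ is
generated by nontrivial irreducible submodules. It is canonical, so it
gives a homomorphism from $\fr g$ to the admissible sections of the
bundle with fiber~$\fr s$.

We lift it successively through the lower central series
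$\fr r=\fr r_1\supset\fr r_2\supset\cdots$. Admissible sections lift, by
the partition of unity. So the obstruction at the $k$th stage lies in
$H^2(\fr g;\mathcal M_k)$, where $\mathcal M_k$ is the space of
admissible sections of the bundle with fiber $\fr r_k/\fr r_{k+1}$. The
algebra $\fr g$ acts on~$\mathcal M_k$ pointwise, through representations
of a fixed dimension. There are only finitely many such representations,
up to isomorphism, so $\mathcal M_k$ is a sum of finite-dimensional
modules. Hence the obstruction vanishes, by Whitehead's Lemma.

In the $j$th chart, the kernel of $\mathbf n\to TU$ is contained in the
compact algebra~$\fr k_j$. It therefore cannot contain a nonzero quotient
of~$\fr g$.

\step{2}{We have $\omega=\sigma+d\theta$, where $\sigma$ and $\theta$ are
admissible, and $\sigma$ is closed and everywhere degenerate.}
Let $\fr g$ act on admissible $2$-forms by the Lie derivatives along the
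fields~$\xi_Y$. These fields annihilate admissible functions, so the
action is again pointwise, and every form generates a finite-dimensional
module. Let $\sigma$ be the projection of~$\omega$ to the invariants in
the module generated by~$\omega$. This module consists of closed forms.
So $\sigma$ is closed, and $\omega-\sigma$ is a sum of terms
$\mathcal L_{\xi_Y}\omega'=d\,\iota_{\xi_Y}\omega'$, with $\omega'$
admissible.

The functions $\sigma(\xi_Y,\xi_{Y'})$ are admissible, so they are
annihilated by~$\fr g$. Since $\sigma$ is invariant, at each point they
define an invariant skew form on~$\fr g$. Such a form is zero. Therefore
\[
\iota_{[\xi_Y,\xi_{Y'}]}\sigma
=\mathcal L_{\xi_Y}\iota_{\xi_{Y'}}\sigma
=d\bigl(\sigma(\xi_{Y'},\xi_Y)\bigr)=0 .
\]
Because $\fr g=[\fr g,\fr g]$, every $\xi_Y$ is in the kernel of~$\sigma$.

\medskip
Now $\sigma^n=0$, so $\omega^n$ is the differential of an admissible
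form. By Lemma~\ref{Stokes}, $U$ has volume zero, which is absurd.
\end{proof}

\begin{eg}
The proposition has no purely local proof. Give
$\GL^+(k,\R)\times\bigl(\mathrm{Mat}_k(\R)/\mathrm{Mat}_k(\Z)\bigr)$ the
symplectic form $\tr(dA\wedge dB)$, and divide by the action
$(A,B)\mapsto(\lambda A,B\lambda^{-1})$ of $\SL(k,\Z)$. The formula
$(A,B)\mapsto(A\gamma^{-1},\gamma B)$ defines a symplectic action of
$\SL(k,\Z)$ on the quotient. The level sets of $\det A$ are invariant,
and they are finite-volume homogeneous spaces of the non-nilpotent group
$\SL(k,\R)\ltimes\mathrm{Mat}_k(\R)$. Here the parameter space
$(0,\infty)$ is not compact.
\end{eg}

\begin{prop}\label{Nilmanifold}
Assume $\Gamma$ satisfies \textup{(F)}. Then $\fr l_j=\fr n_j$, and $P_j$
embeds as an open, conull subset of a compact manifold~$X_j$, such that
\begin{enumerate}
\item each component of~$X_j$ is a nilmanifold $\Delta\backslash N$, where
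$N$ is the simply connected group with Lie algebra~$\fr n_j$,
\item $\fr n_j$ consists of the left-invariant vector fields, and
\item the action of\/ $\Gamma\times K_j$ extends to an affine action
on~$X_j$.
\end{enumerate}
\end{prop}

\begin{proof}
We omit the index~$j$. Let $A$ be the identity component of a maximal
split torus of~$G$. For $a\in A$, let $\fr l_a$ be the subalgebra spanned
by the eigenvectors of~$a$ in~$\fr l$ with eigenvalue $\le1$. Each simple
factor has real rank at least~$2$, so there is a finite set
$A_0\subset A$ such that
\begin{itemize}
\item each $a\in A_0$ projects nontrivially to every simple factor, and
\item any two weight spaces of~$\fr l$ lie in a common~$\fr l_a$, with
$a\in A_0$.
\end{itemize}
(For opposite weights, take $a$ in their kernel.) Every $\fr l_a$
contains~$\fr l^G$.

\step{1}{After conjugating $A$, almost every leaf of\/~$\fr l_a$ in~$P$
is complete, for each $a\in A_0$.}
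On the suspension $(G\times P)/\Gamma$, let $\xi\in\fr l$ act at $[g,p]$
as the field $g^{-1}\xi$. Give the leaves of~$\fr l_a$ the metric coming
from an inner product that makes the weight spaces orthogonal. Then $a$
does not expand the leaves, and $a$ is ergodic, by Moore's theorem. On a
compact set of positive measure, the leafwise closed balls of some
radius~$\epsilon$ are compact. Almost every point enters this set under a
positive power of~$a$, so its leafwise closed $\epsilon$-ball is compact.
By Fubini's theorem, such points are dense in almost every leaf. Hence
almost every leaf is complete. Now restrict to a typical fiber of the
suspension.

\step{2}{The manifold $P$ is an open, conull subset of a finite union~$X$
of spaces $\Delta\backslash L$, on which $\Gamma\times K$ acts affinely.
Here $L$ is simply connected, with Lie algebra~$\fr l$, and $\Delta$ is a
lattice.}
By Step~1 and Palais's theorem \cite{Palais}, the simply connected group
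of each~$\fr l_a$ acts on a conull subset of~$P$, preserving~$\eta$.
Choose a basis $\xi_1,\dots,\xi_r$ of~$\fr n$ that consists of weight
vectors and is adapted to the lower central series. The nilpotent group
$N$ is presented by the one-parameter groups $\exp(t\xi_i)$ and their
pairwise commutator relations. Each of these relations involves only
basis vectors that lie in a single~$\fr l_a$. So the flows of the~$\xi_i$
define a continuous homomorphism $N\to\Aut(P,\eta)$. For the same reason,
this extends to a continuous homomorphism~$\varphi$ on $L_1\ltimes N$,
where $L_1$ is the simply connected group of~$\fr l^G$.

On each compact subset of~$P$, small elements act through~$\varphi$ by
the local flows of~$\fr l$, almost everywhere. This property
determines~$\varphi$, because the group is generated by one-parameter
subgroups whose vector fields are complete almost everywhere. Hence
$\Gamma\times K$ normalizes~$\varphi$.

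Realize $\varphi$ as a Borel action \cite{Mackey}. Since
$\fr l=\fr l^G+\fr n$, almost every orbit has positive measure. The group
$\Gamma$ is ergodic, so it permutes these orbits transitively, and there
are only finitely many of them. Let $X$ be their union. By Fubini's
theorem, the measure-space isomorphism $P\to X$ agrees almost everywhere
with a smooth map that intertwines the vector fields. This map is a
submersion and is injective on a conull set, so it is an open embedding.
Thus, $\fr l$ consists of complete vector fields that trivialize~$TX$ and
preserve a finite volume. The assertion follows.

\step{3}{We have $L=N$.}
Let $\Gamma_0$ be the stabilizer of a component $\Delta\backslash L$. It
is ergodic on this component, and it satisfies~(F). Let $H$ be the
closure of~$\Delta N$. Since $G$ acts trivially on $L/N$, the action
of~$\Gamma_0$ descends to an action on $H\backslash L$ that commutes
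with~$L$. It is therefore given by a homomorphism to the Lie group
$N_L(H)/H$. This group is compact, because it acts properly on
$H\backslash L$ and preserves a probability measure. By~(F), the image is
finite. By ergodicity, $H\backslash L$ is a point. So $\Delta$ has dense
image in $L/N$. Auslander's theorem \cite[Thm.~8.24]{Raghunathan} now
shows that $L/N$ is solvable.

If $L\ne N$, there is a surjective homomorphism $\tau\colon L/N\to\R$.
Compose $\tau$ with a Borel section $\Delta\backslash L\to L$, to get a
function~$s$ whose level sets are null. Since $\Gamma_0$ acts affinely
and fixes~$\tau$, the cocycle $s(\gamma x)-s(x)$ takes its values in a
countable subgroup $R$ of~$\R$. By property~$(T)$, it is a coboundary as
a cocycle into the discrete group~$R$ \cite[Thm.~9.1.1]{ZimmerBook}. (The
same device appears at the end of \cite[\S2]{WitteZimmer}.) So $s$
differs from an $R$-valued function by an invariant function, which is
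constant. This is impossible, because the level sets of~$s$ are null.

Lattices in nilpotent groups are cocompact, so $X$ is compact.
\end{proof}

\section{The topological setting}\label{TopSect}

We assume from now on that $\Gamma$ satisfies~(F). Cohomology means
\v Cech cohomology with complex coefficients.

\begin{defn}
Fix $\gamma\in\Gamma$ and $t\in\C$. A compact metrizable $\Gamma$-space
is \emph{$(\gamma,t)$-negligible} if $\gamma^*-t$ is bijective on
$H^*(S)$, for every closed $\Gamma$-invariant subset~$S$.
\end{defn}

\begin{rem}\label{Permanence}
The map $\gamma^*-t$ is an endomorphism of the usual exact sequences and
spectral sequences \cite{Bredon}. This gives three rules.
\begin{enumerate}
\item A finite union of closed, invariant, negligible subsets is
negligible, by the Mayer--Vietoris sequence.
\item If a $\Gamma$-invariant continuous map between compact metrizable
spaces has negligible fibers, then its source is negligible, by the Leray
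spectral sequence.
\item Suppose $S$ is negligible, and a compact Lie group~$K$ acts on~$S$
with finite stabilizers, commuting with~$\Gamma$. Then $S/K$ is
negligible. Indeed, for each closed $(\Gamma\times K)$-invariant
subset~$S_1$, there is a spectral sequence
$H^p(BK;H^q(S_1))\Rightarrow H^{p+q}(S_1/K)$.
\end{enumerate}
\end{rem}

\begin{lem}\label{Thin}
Let $X=X_j$ and $\fr n=\fr n_j$, and let $S$ be a proper, closed,
$\Gamma$-invariant subset of~$X$.
\begin{enumerate}
\item The set $S$ lies in a finite union of compact submanifolds
\textup(with boundary\textup) of codimension at least~$2$.
\item Suppose that, for every proper $G$-invariant subalgebra $\fr h$
of\/~$\fr n$, no eigenvalue of~$\gamma$ on $\bigwedge^*\fr h$ is the
product of~$t$ with a root of unity. Then $S$ is $(\gamma,t)$-negligible.
\end{enumerate}
\end{lem}

\begin{proof}
The space $X$ is the quotient of the Lie group $N\rtimes\Gamma$ by a
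cocompact lattice, and the Zariski closure of the adjoint image
of~$\Gamma$ is semisimple, with no compact factors. So the theorems of
Benoist and Quint \cite[Thms.~1.1 and~1.5]{BenoistQuint} apply. They give
the following facts.
\begin{itemize}
\item Each orbit closure $Y$ is a finite union of compact orbits of a
connected subgroup of~$N$ that is normalized by~$\Gamma$, and $\Gamma$ is
ergodic for the Haar measure on~$Y$.
\item The orbit closures, identified with their Haar measures, form a
compact set.
\item If $Y_k\to Y$, then, for large~$k$, we have $Y_k\subset Yl_k$, with
$l_k\to e$ in $N^G=\exp\fr n^G$.
\end{itemize}

We induct on the largest dimension~$d$ of an orbit closure in~$S$,
starting from $S=\emptyset$. Let $\mathcal Y$ be the set of
$d$-dimensional orbit closures in~$S$. It is compact.

Let $Y\in\mathcal Y$, and let $\fr h$ be the corresponding proper
$G$-invariant subalgebra. By Nomizu's theorem \cite{Nomizu}, each
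eigenvalue of~$\gamma^*$ on $H^*(Y)$ is the product of a root of unity
with an eigenvalue of~$\gamma$ on $\bigwedge^*\fr h$. The induction
hypothesis applies to the proper closed invariant subsets of~$Y$. So $Y$
is negligible, under the assumption in~(2).

Let $B$ be a small closed ball in a complement to $\fr h^G$ in~$\fr n^G$.
Then $T_Y=Y\exp B$ is an invariant submanifold that is equivariantly
diffeomorphic to $Y\times B$, with $\Gamma$ acting trivially on~$B$. Its
codimension is at least~$2$, because $\fr h\not\supset\fr n'$. If $Y$ is
negligible, then so is~$T_Y$. By the third fact, $T_Y$ contains every
orbit closure that is close enough to~$Y$.

Thus, a finite union $T$ of sets~$T_Y$ contains every orbit closure in a
neighborhood of~$\mathcal Y$. Let $S'$ be the closure of $S\setminus T$.
Suppose that some $x\in S'$ has its orbit closure in~$\mathcal Y$. Take
$x_k\to x$, with $x_k\in S\setminus T$. A subsequence of the orbit
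closures of the~$x_k$ converges. The limit lies in~$S$ and contains~$x$,
so it belongs to~$\mathcal Y$. Hence $x_k\in T$ for some~$k$, which is a
contradiction. So the induction hypothesis applies to~$S'$. Since
$S\subset S'\cup T$, both assertions follow.
\end{proof}

We will construct a differential form from an expanding subspace. The
next lemma chooses that subspace so that the form has no monodromy.

\begin{lem}\label{Element}
There is a semisimple element $h\in\fr g_\C$, conjugate to~$-h$, with the
following properties. For a real $G$-module~$V$, the eigenvalues of~$h$
on~$V_\C$ are integers. Let $V^+$ and $V^-$ be the sums of its positive
and of its negative eigenspaces, and put $\delta(z)=\det(z|_{V^+})$ for
$z\in\GL(V)^G$. Then
\begin{enumerate}
\item $V^+\ne0$, unless $V$ is trivial;
\item $\delta(z)$ is real, and $\delta(z)=\pm1$ if some lattice in~$V$ is
preserved by~$z$ and by a finite-index subgroup of\/~$\Gamma$; and
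\item if $G$ preserves a symplectic form on~$V$, then $\dim V^+$ is even,
and $\delta(z)=1$ whenever $z$ preserves this form.
\end{enumerate}
The same holds for every conjugate of~$h$, with the same
function~$\delta$.
\end{lem}

\begin{proof}
Each simple ideal of~$\fr g_\C$ has rank at least~$2$. In an ideal of
type~$C_r$ (including $B_2=C_2$), let $h_i$ be the sum of the coroots of
two orthogonal long roots. In any other ideal, a long root lies in a
subsystem of type~$A_2$; let $h_i$ be twice its coroot. In both cases,
$h_i$ is the neutral element of an $\fr{sl}_2$-triple, and $\tr(h_i^2)$
is divisible by~$4$ in every representation. So the same is true of
$h=\sum h_i$. Assertion~(1) is clear.

(2) Let $\sigma$ be complex conjugation on~$V_\C$, or, if a lattice is
given, any field automorphism of~$\C$, acting through the rational
structure of the lattice. Then $\sigma$ preserves the image of~$\fr g_\C$
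in $\fr{gl}(V_\C)$. (In the second case, this follows from Borel
density.) The conjugacy class of~$h$ is determined by the root system, so
$\sigma$ preserves it too. Hence $\sigma$ fixes~$\delta(z)$. In the
second case, $\delta(z)$ is therefore a rational algebraic unit.

(3) Restrict $V_\C$ to the $\fr{sl}_2$-triple. The irreducible summands
of odd dimension are orthogonal, so they have even multiplicity. A
summand of dimension~$2r$ contributes $r$ to $\dim V^+$, and it
contributes $r(4r^2-1)/3\equiv r\pmod2$ to $\frac12\tr(h^2)$. Therefore
$\dim V^+\equiv\frac12\tr(h^2)\equiv0\pmod2$.

If $z$ preserves the form, then its generalized eigenspaces $V_\zeta$ and
$V_{1/\zeta}$ are dual modules, so $\dim V_\zeta^+=\dim V_{1/\zeta}^+$.
Hence $\delta(z)=(-1)^{\dim V_{-1}^+}$. This equals~$1$, because $V_{-1}$
is itself a symplectic module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
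We use Notation~\ref{Atlas}. If $\fr n_j=0$, then $P_j$ is finite, by
Proposition~\ref{Nilmanifold}. In that case, a finite-index subgroup acts
trivially on~$U_j$, and hence, by analyticity, on all of~$M$. This is
contrary to hypothesis, so $\fr n_j\ne0$.

\step{1}{The orbifolds $\cX_j=(X_j\times D_j)/K_j$ glue to a compact
$\Gamma$-orbifold $\cX$ that contains $U$ as a dense open subset.}
The group $K_j$ acts on~$X_j$ with finite stabilizers, because
$\fr k_j\subset\fr l_j$. So $\cX_j$ is an orbifold that contains~$U_j$,
and it maps properly to $D_j/K_j\subset\cE_0$.

Fix a point $\bigl((p,w),(p',w')\bigr)$ of~$Q_{ij}$, with transition~$z$.
Let $X$ and $X'$ be the components of $X_i$ and~$X_j$ that contain $p$
and~$p'$. Let $\Omega$ consist of the points $q\in X\cap P_i$ with
$\Theta_i(q,w)\in U_j$, and define $\Omega'\subset X'$ symmetrically. By
Lemma~\ref{Thin}(1), the sets $\Omega$ and $\Omega'$ are connected, and
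their completions in left-invariant path metrics are $X$ and~$X'$.

Consider the connected subset of~$Q_{ij}$, through the chosen point, on
which $w$, $w'$ and~$z$ are constant. It projects injectively
to~$\Omega$. The image is open, by Lemma~\ref{Transition}, and it is
closed, because $Q_{ij}\to U_i\cap U_j$ is proper. The same holds
for~$\Omega'$. So this subset is the graph of a diffeomorphism
$\Omega\to\Omega'$ that takes each $\xi\in\fr n_i$ to~$z\xi$. Passing to
the completions, we obtain
\begin{equation}\label{Affine}
\text{an affine isomorphism $X\to X'$, with derivative $z$, that takes
$p$ to~$p'$.}
\end{equation}

Keep $p$ fixed and let $w$ vary. Locally, we may choose $p'$, $w'$
and~$z$ to depend smoothly on~$w$, and then so does the
map~\eqref{Affine}. Hence the identity map of $U_i\cap U_j$ extends to an
isomorphism of orbifolds between the parts of $\cX_i$ and~$\cX_j$ over
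the overlap in~$\cE_0$. By density, these extensions are equivariant and
satisfy the cocycle condition. The glued orbifold~$\cX$ maps properly
to~$\cE_0$, so it is compact. Over $\{\chi_j>0\}$, the set $U$ is
contained in~$U_j$, so $U$ is an open subset of~$\cX$. Every admissible
form extends smoothly to~$\cX$.

\step{2}{We may identify all of the modules $V_j$ with one module~$V$, in
such a way that $\delta(z)=\pm1$ for every transition~$z$.}
Let $\gr\fr n_j$ be the graded algebra of the lower central series. Each
component $\Delta\backslash N$ of~$X_j$ determines a lattice in
$\gr\fr n_j$, which is independent of the base point. These lattices form
a single finite $\Gamma$-orbit~$\mathcal L_j$. By \eqref{Affine}, each
transition carries $\mathcal L_i$ to~$\mathcal L_j$.

Since $\cE_0$ is connected, we may use chains of transitions to identify
every triple $(V_j,\fr n_j,\mathcal L_j)$ with one triple
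$(V,\fr n,\mathcal L)$. Then some power of each transition preserves a
lattice in~$\mathcal L$. Since $V'=\fr n'$, we may compute $\delta(z)$ on
$\gr\fr n$. So Lemma~\ref{Element}(2) gives $\delta(z)=\pm1$.

\step{3}{Choice of $\gamma$.}
A finite-index subgroup $\Gamma_0$ preserves a lattice in $\gr\fr n$, so
the eigenvalues of its elements on $\bigwedge^*\fr n$ are algebraic
numbers of bounded degree. Hence there is an integer~$r$ with this
property: if a ratio of two eigenvalues of one element of~$\Gamma_0$ is a
root of unity, then it is an $r$th root of unity. By Zariski density,
there is a regular semisimple $\gamma\in\Gamma_0$, such that $\gamma^r$
has as many distinct eigenvalues as the module $\bigwedge^*\fr n_\C$ has
weights. Let $T$ be the maximal torus of~$G_\C$ that contains~$\gamma$.
For distinct weights $\lambda$ and~$\mu$ of~$T$ on
$\bigwedge^*\fr n_\C$, the ratio $\lambda(\gamma)/\mu(\gamma)$ is not a
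root of unity.

Conjugate $h$ into the Lie algebra of~$T$. Let $u=\dim V^+=\dim V^-$. By
Lemma~\ref{Element}, $u$ is positive and even. Let $\lambda^\pm$ be the
weight of $\bigwedge^uV^\pm$, and put $t^\pm=\lambda^\pm(\gamma)$. These
numbers are not roots of unity, because $\bigwedge^0\fr n$ has the
trivial weight.

A proper $G$-invariant subalgebra $\fr h$ of~$\fr n$ does not
contain~$\fr n'$, so $\fr h^\pm\ne V^\pm$. Comparing eigenvalues of~$h$
shows that $\lambda^\pm$ is not a weight of $\bigwedge^*\fr h_\C$. So
Lemma~\ref{Thin}(2) applies to both $t^+$ and~$t^-$.

Put $S=\cX\setminus U$. Each fiber of $S\to\cE_0$ is the quotient of a
proper, closed, invariant subset of some~$X_j$ by a closed subgroup
of~$K_j$. By Remark~\ref{Permanence},
\begin{equation}\label{Bijective}
\text{$\gamma^*-t^+$ and $\gamma^*-t^-$ are bijective on $H^*(S)$.}
\end{equation}

\step{4}{There are closed $u$-forms $\kappa^\pm$ on~$\cX$, such that
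$\gamma^*\kappa^\pm=t^\pm\kappa^\pm$, and
$\int_{\cX_0}\kappa^+\wedge\kappa^-\wedge\omega^{n-u}\ne0$ for each
component $\cX_0$ of~$\cX$.}
Let $\kappa_0^\pm$ be a volume form on~$V^\pm$, extended to~$V_\C$ by
projection along the other eigenspaces of~$h$. Each $z\in\GL(V)^G$
multiplies both of these forms by~$\delta(z)$.

The group $\GL(V)^G$ acts on the space of $G$-invariant symplectic forms
$\omega_0$ on~$V$. Every orbit is open, because each invariant skew form
can be written as $\omega_0(A\,\cdot,\cdot)+\omega_0(\cdot,A\,\cdot)$,
with $A\in\fr{gl}(V)^G$. By Lemma~\ref{Element}(3), there is a locally
constant function $\varepsilon$ on this space, with values~$\pm1$, such
that $\varepsilon(z^*\omega_0)=\operatorname{sgn}\delta(z)\,
\varepsilon(\omega_0)$. By Step~2, the formula
\[
\kappa^\pm=\varepsilon(\beta_j^*\omega)\,(\beta_j^{-1})^*\kappa^\pm_0
\]
is independent of~$j$ and of the point chosen in a fiber of~$\Theta_j$.
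It defines admissible forms, with $\gamma^*\kappa^\pm=t^\pm\kappa^\pm$.

The $K_j$-orbits in $X_j\times D_j$ are tangent to $\fr k_j\oplus W_j$,
on which $h$ is zero. So $\kappa^\pm$ lifts to a left-invariant form
on~$X_j$, namely the volume form of~$\fr n^\pm$. The differential of this
form has the same extreme $h$-weight. It is therefore the wedge product
of the form with the functional $\xi\mapsto\tr(\ad\xi|_{\fr n^\pm})$ on
the zero eigenspace, up to sign. This functional vanishes, because
$\fr n$ is nilpotent. Thus $d\kappa^\pm=0$.

Let $J(\omega_0)$ be the determinant of the pairing
$\omega_0\colon V^+\times V^-\to\C$, in fixed bases. Then
$\kappa^+\wedge\kappa^-\wedge\omega^{n-u}$ is a nonzero constant multiple
of $J(\beta_j^*\omega)^{-1}\omega^n$. We have
$J(z^*\omega_0)=\delta(z)^2J(\omega_0)$, with $\delta(z)$ real, so the
argument of~$J$ is locally constant. Hence the integral over each
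component is nonzero.

\step{5}{The number $t^+$ is an eigenvalue of $\gamma^*$ on $H^u(M)$.}
Consider the equivariant exact sequence
\[
H^{u-1}(S)\longrightarrow H^u_c(U)\longrightarrow H^u(\cX)
\longrightarrow H^u(S).
\]
By the injectivity in \eqref{Bijective}, the classes $[\kappa^\pm]$
vanish on~$S$. So they lift to classes $\alpha^\pm\in H^u_c(U)$. By the
surjectivity in \eqref{Bijective}, we may correct $\alpha^+$ by an
element of $H^{u-1}(S)$, so that $\gamma^*\alpha^+=t^+\alpha^+$.

Let $\alpha_0^-$ be the part of~$\alpha^-$ that is supported in one
component~$\cX_0$. Since $U$ is also an invariant open subset of~$M$,
extension by zero sends $\alpha^+$ and $\alpha^-_0$ to classes on~$M$,
and
\[
\int_M\alpha^+\wedge\alpha_0^-\wedge\omega^{n-u}
=\int_U\alpha^+\wedge\alpha_0^-\wedge\omega^{n-u}
=\int_{\cX_0}\kappa^+\wedge\kappa^-\wedge\omega^{n-u}\ne0 .
\]
Thus, the image of~$\alpha^+$ in $H^u(M)$ is nonzero. It is an
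eigenvector, with eigenvalue~$t^+$.

\medskip
The map $\gamma^*$ preserves the integral lattice in $H^u(M;\R)$, and
$t^+$ is not a root of unity. By Kronecker's theorem, $\gamma^*$ has an
eigenvalue of modulus greater than~$1$.
\end{proof}

\begin{eg}
An invariant volume cannot take the place of the symplectic form in
Theorem~\ref{Main}. If $\Lambda$ is a cocompact lattice in $\SL(k,\R)$,
then $\SL(k,\Z)$ acts on $\SL(k,\R)/\Lambda$ by analytic,
volume-preserving diffeomorphisms that are isotopic to the identity. On
the other hand, symplectic actions with infinite image do exist. The
action of $\SL(k,\Z)$ on $\mathbb T^k\times\mathbb T^k$ by
$\gamma\oplus{}^t\gamma^{-1}$ is one.
\end{eg}

\end{document}
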